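# A short proof of Lanari's theorem on cylinders in Grothendieck ∞-groupoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lanari proved that the cylinders in a Grothendieck ∞-groupoid carry natural systems of compositions, identities and inverses, by constructing each operation separately. We obtain all of them, and every other operation of the coherator, from one lifting argument. A supplementary section, not needed for his theorem, shows that the operations can be chosen to commute with both ends of the cylinder.

## 1. Introduction

Fix a coherator $\mathfrak C$ and call its models ∞-groupoids. Lanari [L1] defines a functor $\mathrm{Cyl}\colon\Theta_0\to\infty\text{-}\mathrm{Gpd}$ on the category of globular sums. It gives a globular set of cylinders $(\mathbb PX)_n=\mathrm{Hom}(\mathrm{Cyl}\,D_n,X)$, with two end maps $p_0,p_1\colon\mathbb PX\to X$.

Let $\mathfrak D$ be the globular theory freely generated by the following operations, for cells $x\colon a\to b$ and $y\colon b\to c$ of every positive dimension:

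- composites $y\circ x\colon a\to c$;
- identities $1_a\colon a\to a$, with cells $x\to 1_b\circ x$ and $x\to x\circ 1_a$;
- inverses $x^{-1}\colon b\to a$, with cells $1_a\to x^{-1}\circ x$ and $1_b\to x\circ x^{-1}$.

**Lanari's theorem** [L1, Theorem 6.5]. *The functor $\mathrm{Cyl}$ extends to $\mathfrak D$. Equivalently, $\mathbb PX$ carries systems of compositions, identities and inverses, naturally in $X$.*

### Previous work

Lanari's proof rests on two standard facts: the contractibility of globular sums and Ara's division lemma [A, Lemma 4.12]. He constructs a composite of a cylinder with two cells, and a comparison cylinder for that composite. He then runs separate inductions for composites, identities, unit cells, inverses and cancellation cells. This is the only direct proof of the whole theorem that I know.

Lanari later built a path object for 3-groupoids [L2]. Benjamin, Markakis, Offord, Sarti and Vicary [BMOSV] construct composites of cylinders in weak ω-categories by a naturality operation. Taylor [T] gives another presentation of Lanari's cylinders. For the strict case see [LMW].

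### What is new

The theory $\mathfrak D$ prescribes only the sources and targets of its operations, and the same is true of $\mathfrak C$. So no formulas for the operations on cylinders are needed: they can be lifted from $X$ along $p_0$.

**Theorem A.** *The functor $\mathrm{Cyl}$ extends to $\mathfrak C$. More precisely, $\mathbb PX$ has an ∞-groupoid structure, natural in $X$, for which $p_0$ is a morphism.*

Lanari's theorem follows by restriction along a morphism $\mathfrak D\to\mathfrak C$. The proof uses the same two standard facts as his, and replaces all the constructions listed above by one paragraph. Sections 2 and 3 give it in full, including proofs of the two facts. We take only definitions from [L1].

Lanari's statement requires no compatibility with $p_0$ or $p_1$. His particular operations, however, act on both ends by the corresponding operations of $X$. Section 4 recovers this extra feature, again for all of $\mathfrak C$ at once.

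**Theorem B.** *The structure in Theorem A can be chosen so that both $p_0$ and $p_1$ are morphisms.*

### Credit

Lifting a free structure along a trivial fibration is a form of the homotopy invariance principle of Boardman and Vogt [BV]. Lanari knew that $p_0$ is a trivial fibration [L1, Proposition 6.2], but did not use this for his theorem. Our proof of the division lemma follows the usual plan of cancelling a whisker against its inverse [LMW, A, FHM]. Cylinders that double only some cells appear in [BMOSV], and coskeletal truncation appears in [HL].

Theorem B is closely tied to Henry's pushout conjecture [H]; see the final remark. I recall an announced proof of that conjecture (OpenAI, *The Grothendieck homotopy hypothesis via elementary expansions*, 2026). I could not consult that text or confirm the reference, and nothing here depends on it. I claim no priority for Theorem B, and the descending induction on expansions in Section 4 may be due to that work.

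## 2. Definitions

### Globular sets

Give every globular set one formal $(-1)$-cell, which is the source and target of all 0-cells. Two cells are *parallel* if they have the same source and the same target. For parallel $(n-1)$-cells $a,b$, let $X(a,b)$ be the set of $n$-cells $a\to b$. Write $s_kx$ and $t_kx$ for the $k$-dimensional source and target of $x$.

A *globular sum* is the globular set of a walk, that is, of a finite sequence of nonnegative integers that starts and ends at $0$ and moves by steps $\pm1$. Each entry $d$ is a $d$-cell. Its source and target are the nearest entries $d-1$ to its left and to its right. The usual table of dimensions lists the peaks and valleys of the walk.

### Coherators

We use the standard definition [M; L1, §2], read on models. A *cellular theory* is given by a well-ordered list of operation symbols. Each symbol $\rho$ has:

- a dimension $n\ge1$;
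- an arity $A$, which is a globular sum with $\dim A\le n$;
- a source $f$ and a target $g$, which are parallel $(n-1)$-dimensional operations of arity $A$ in the theory generated by the earlier symbols.

A *model* is a globular set $X$ with an $n$-cell
$$\rho(\xi)\colon f(\xi)\to g(\xi)$$
for every symbol $\rho$ and every globular map $\xi\colon A\to X$. Morphisms are globular maps that preserve these cells. The category of models is cocomplete, so we can freely attach a cell with given parallel source and target. Write $FA$ for the free model on $A$. For a globular sum $A$, its cells are the operations of arity $A$.

A *coherator* is a cellular theory such that, for every globular sum $A$ with $\dim A\le m+1$, any two parallel $m$-cells $f,g$ of $FA$ admit a cell $f\to g$. The theory $\mathfrak D$ is cellular. Choosing images for its symbols in order therefore gives a morphism $\mathfrak D\to\mathfrak C$. From now on all models are models of $\mathfrak C$.

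Write $x\simeq y$ if there is a cell $x\to y$. Identities, inverses and composites show that this is an equivalence relation. Put $\pi(a,b)=X(a,b)/{\simeq}$. For $0\le N\le\infty$, call $X$ *$N$-connected* if $x\simeq y$ for all parallel cells of dimension at most $N$.

### Whiskering

For a $(k+1)$-cell $u$ and an $n$-cell $x$ with $n>k$, fix $n$-dimensional operations
$$u*_kx\quad(\text{if }t_kx=su),\qquad x*_ku\quad(\text{if }s_kx=tu).$$
For $n=k+1$ both are the same chosen composition. For $n>k+1$ they commute with source and target in the variable $x$. Such operations exist by induction on $n$, and our arguments work for any choice. To match [L1], take $*_k$ to be the $k$-fold suspension of the operations called $w$ there.

A *whiskering of $n$-cells* is a finite, possibly empty, composite
$$W\colon X(a,b)\to X(a',b')$$
of maps $u*_k-$ and $-*_ku$, with *levels* $k<n$. The same formula sends an $(n+1)$-cell $x\to y$ to a cell $Wx\to Wy$. So $W$ induces a map $\pi(a,b)\to\pi(a',b')$.

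### Cylinders

For $k\ge0$ we define a globular set $P^kX$, functorial in $X$, with maps $p_0,p_1$ to $X$. In dimensions below $k$ it is $X$, and $p_0,p_1$ are identities. For $n\ge k$, an $n$-cell $C\colon S\to T$ between parallel $(n-1)$-cells is a tuple $(S,T,x,y,\alpha_C)$, where
$$x\colon p_0S\to p_0T,\qquad y\colon p_1S\to p_1T,\qquad \alpha_C\colon Lx\to Ry. \tag{1}$$
Its ends are $p_0C=x$ and $p_1C=y$. We call the $(n+1)$-cell $\alpha_C$ its *filler*.

Here $L$ and $R$ are whiskerings that depend only on $(S,T)$. For $n=k$ they are identities. For $n>k$ they are
$$Lx=\alpha_T*_{n-1}L'x,\qquad Ry=R'y*_{n-1}\alpha_S, \tag{2}$$
where $L',R'$ belong to the common boundary of $S$ and $T$. Both cells in (2) go from $L'p_0S$ to $R'p_1T$. Thus **$L$ and $R$ have the same codomain, and all their levels are at least $k$.**

We have $P^0=\mathbb P$. Indeed, in [L1, Definitions 5.2–5.3] a 0-cylinder is a 1-cell. An $n$-cylinder from $x$ to $y$ consists of two 1-cells $u^-,u^+$ and an $(n-1)$-cylinder from $u^+*_0x$ to $y*_0u^-$ in a hom ∞-groupoid. Unrolling this recursion gives (1) and (2).

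For a globular sum $A$, the functor $X\mapsto\mathrm{Hom}(A,P^kX)$ is represented by an ∞-groupoid $\mathrm{Cyl}^kA$, obtained by freely attaching the data (1) in order of dimension. It has one generator $a$ for each cell of $A$ of dimension below $k$. For every other cell $a$ it has three generators
$$a_0,\qquad a_1,\qquad \alpha_a\colon La_0\to Ra_1 .$$
Thus $\mathrm{Cyl}^0=\mathrm{Cyl}$. By the Yoneda lemma, extending $\mathrm{Cyl}$ to a globular theory is the same as making $\mathbb PX$ a model of that theory naturally in $X$.

## 3. Proof of Lanari's theorem

We first prove the two standard facts.

**Lemma 1.**

(a) *If $Y$ is obtained from $X$ by attaching cells of dimension greater than $N$, then $X\to Y$ is bijective in dimensions at most $N$.*

(b) *For every globular sum $A$, the ∞-groupoid $FA$ is ∞-connected.*

*Proof.* (a) Factor the underlying globular map as $X\to Z\to Y$, where $Z$ agrees with $X$ up to dimension $N$. Above dimension $N$, a cell $S\to T$ of $Z$ is a cell of $Y$ between the images of $S$ and $T$.

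Interpret the symbols on $Z$ in order, so that both maps preserve them. A symbol of dimension at most $N$ has arity of dimension at most $N$, and we interpret it as in $X$. We interpret any other symbol by the unique lift of its value in $Y$.

The attached cells lift to $Z$. So $Z\to Y$ has a section extending $X\to Z$, which proves (a).

(b) Given $m$, delete from $A$ all cells of dimension greater than $m+1$, together with their targets. This removes the excursions of the walk above height $m+1$, and leaves a globular sum $A'$ of dimension at most $m+1$. By (a), parallel $m$-cells of $FA$ come from parallel $m$-cells of $FA'$. There they are joined by a cell, because $\mathfrak C$ is a coherator. ∎

**Lemma 2 (division).** *Every whiskering of $n$-cells induces a bijection $\pi(a,b)\to\pi(a',b')$.*

*Proof.* Fix $n$. It suffices to treat a single whisker, and we use descending induction on its level $k<n$. Let $W=u*_k-$ and $V=u^{-1}*_k-$. The argument for whiskers on the right is the same.

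For every $m>k$ and every $m$-cell $x$ with $t_kx=su$, we construct a cell
$$Hx\colon H(sx)\to H(tx)\quad\text{of }P^{k+1}X,\qquad\text{with ends }x\text{ and }VWx,$$
naturally in $(X,u,x)$. Here $H$ is the identity on $k$-cells. By induction on $m$, only the filler is missing. The universal pair $(x,u)$ lives in the free model on the globular sum $D_m\amalg_{D_k}D_{k+1}$. Choose the filler there by Lemma 1(b), and take its image in $X$.

For $x\in X(a,b)$, the filler of $Hx$ gives
$$Lx\simeq R(VWx).$$
Here $L$ and $R$ depend only on $(Ha,Hb)$ and have levels greater than $k$. They are bijective on classes by the induction hypothesis; for $k=n-1$ they are identities. Hence $VW$ is bijective on classes.

The same conclusion for $u^{-1}$ says that $UV$ is bijective on classes, where $U=(u^{-1})^{-1}*_k-$. So $V$ is both surjective and injective on classes, and therefore $W$ is bijective on classes. ∎

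**Corollary 3.** *Let $S,T$ be parallel cells of $P^kX$. Every $x\colon p_0S\to p_0T$ equals $p_0C$ for some $C\colon S\to T$. The same holds for $p_1$.*

*Proof.* This is trivial if $\dim x<k$. Otherwise Lemma 2, applied to $R$, gives $y$ with $Lx\simeq Ry$, which is what (1) requires. For $p_1$, apply Lemma 2 to $L$. ∎

**Proof of Theorem A.** We interpret the symbols of $\mathfrak C$ in order. Let $\rho$ have arity $A$, source $f$ and target $g$. Suppose that the earlier symbols act on $\mathbb PX$ naturally in $X$ and are preserved by $p_0$. Let $\eta\colon A\to\mathbb P(\mathrm{Cyl}\,A)$ be the universal map. The cylinders $f(\eta)$ and $g(\eta)$ are parallel, and
$$\rho(p_0\eta)\colon\ p_0f(\eta)\to p_0g(\eta).$$
By Corollary 3, this cell lifts to a cylinder $C_\rho\colon f(\eta)\to g(\eta)$. Every $\xi\colon A\to\mathbb PX$ equals $\mathbb P\varphi\circ\eta$ for a unique $\varphi\colon\mathrm{Cyl}\,A\to X$. Define
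$$\rho(\xi)=\mathbb P\varphi\,(C_\rho).$$
This is natural in $X$. It goes from $f(\xi)$ to $g(\xi)$, because $f$ and $g$ are natural. Its image under $p_0$ is $\varphi(\rho(p_0\eta))=\rho(p_0\xi)$. This completes the induction. ∎

Restricting along $\mathfrak D\to\mathfrak C$ **completes the proof of Lanari's theorem.**

## 4. Supplement: preserving both ends

To prescribe both ends of $C_\rho$, we need a filler between two given parallel cells of $\mathrm{Cyl}\,A$. We will show that $\mathrm{Cyl}\,A$ is ∞-connected.

The argument uses truncated cylinders. For $k\le N\le\infty$, let $P^{k,N}X$ agree with $P^kX$ up to dimension $N$. Above dimension $N$, its cells are tuples $(S,T,x,y)$ as in (1), with no filler.

**Lemma 4.** *Suppose that $\mathrm{Cyl}^kA$ is $N$-connected for every globular sum $A$. Then $P^{k,N}X$ has an ∞-groupoid structure, natural in $X$, for which $p_0$ and $p_1$ are morphisms.*

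*Proof.* Interpret the symbols in order. For $\rho$ of dimension $n$ and arity $A$, we need a natural cell $f(\xi)\to g(\xi)$ with ends $\rho(p_0\xi)$ and $\rho(p_1\xi)$.

If $n>N$, these data already form such a cell. If $n<k$, then $p_0\xi=p_1\xi$, and we take $\rho(p_0\xi)$. If $k\le n\le N$, then $\dim A\le N$, so $\mathrm{Hom}(A,P^{k,N}-)$ is represented by $\mathrm{Cyl}^kA$. The filler exists in this universal case by hypothesis. Transport it to every $X$ as in the proof of Theorem A. ∎

A *complex* is an ∞-groupoid built from the empty one by attaching finitely many cells.

Let $W\colon X(a,b)\to X(a',b')$ be a whiskering of $n$-cells, and let $z\in X(a',b')$. An *expansion of dimension $n$* is the ∞-groupoid $X[y,\alpha]$ obtained by attaching a cell $y\colon a\to b$, and then a cell $\alpha\colon z\to Wy$ or $\alpha\colon Wy\to z$. It is *elementary* if $W$ is the empty composite and $\alpha\colon z\to y$. For example, attaching a pair $(a_1,\alpha_a)$ of generators of $\mathrm{Cyl}^kA$ is an expansion of dimension $\dim a$.

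**Lemma 5.** *Let $Y=X[y,\alpha]$ be an expansion of dimension $n$.*

(a) *$X$ is a retract of $Y$.*

(b) *$Y$ is a retract of an ∞-groupoid obtained from $X$ by two elementary expansions, of dimensions $n$ and $n+1$.*

*Proof.* Suppose $\alpha\colon z\to Wy$. Lemma 2 gives cells $y_0$ and $\alpha_0\colon z\to Wy_0$ in $X$, which proves (a).

For (b), form $Z$ from $X$ by attaching $y'$ and $\beta\colon y_0\to y'$, and then $\alpha'$ and $\gamma\colon W\beta*_n\alpha_0\to\alpha'$. Map $Y\to Z$ by $(y,\alpha)\mapsto(y',\alpha')$. Apply Lemma 2 in $Y$ to the whiskering $W(-)*_n\alpha_0$. It gives $\bar\beta\colon y_0\to y$ and $\bar\gamma\colon W\bar\beta*_n\alpha_0\to\alpha$. Then $(y',\beta,\alpha',\gamma)\mapsto(y,\bar\beta,\alpha,\bar\gamma)$ is a retraction.

If instead $\alpha\colon Wy\to z$, choose $\alpha_0\colon Wy_0\to z$, which proves (a). Form $Z$ as before, now with $\gamma\colon\alpha_0*_nW(\beta^{-1})\to\alpha'$. Lemma 2 gives $\delta\colon y\to y_0$ in $Y$ with $\alpha_0*_nW\delta\simeq\alpha$. Put $\bar\beta=\delta^{-1}$. Then $\bar\beta^{-1}\simeq\delta$ by Lemma 1(b) for $D_{n+1}$, so $\bar\gamma$ exists and we conclude as before. ∎

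**Proposition 6.** *For every finite $N$, every expansion of an $N$-connected complex is $N$-connected.*

*Proof.* Use descending induction on the dimension $k$ of the expansion. For $k>N$ the claim follows from Lemma 1(a). Let $k\le N$, and assume the claim for all dimensions greater than $k$. Note that retracts of $N$-connected ∞-groupoids are $N$-connected.

**Step 1: $\mathrm{Cyl}^kA$ is $N$-connected for every globular sum $A$.**

Let $K$ be the complex on the generators of $\mathrm{Cyl}^kA$ other than the pairs $(a_1,\alpha_a)$ with $\dim a>k$. Attaching those pairs is a sequence of expansions of dimension greater than $k$. So it suffices to show that $K$ is $N$-connected. For each $k$-cell $a$, rename the generator $\alpha_a\colon a_0\to a_1$ as $h_a\colon a\to a'$.

Form a globular sum $B$ by replacing each entry $k$ in the walk of $A$ by the three entries $k,k+1,k$. This replaces each $k$-cell $a$ by $h_a\colon a\to a'$. It turns each higher cell $a$ into a cell $\tilde a$ with $k$-source $(s_ka)'$ and $k$-target $t_ka$. There is a globular map $w\colon A\to FB$ given by
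$$w(a)=a\quad(\dim a\le k),\qquad w(a)=\tilde a*_kh_{s_ka}\quad(\dim a>k).$$

Let $M=\mathrm{Cyl}^{k+1}A\amalg_{FA}FB$ be the pushout that identifies the $p_1$-end with $w$. Its generators are the cells $a$ with $\dim a\le k$, the cells $a',h_a$ with $\dim a=k$, and, for each $a$ with $\dim a>k$, the three cells
$$a_0,\qquad\tilde a,\qquad\beta_a\colon La_0\to R(\tilde a*_kh_{s_ka}). \tag{3}$$
Here $L,R$ are those of $P^{k+1}$, and their whiskers are cells $\beta_b$ with $\dim b<\dim a$. The boundary of $a_0$ lies in $K$, and that of $\tilde a$ lies in $B$.

For example, let $k=0$ and let $A$ be a single arrow $x\colon a\to b$. Then $K$ is free on $a'\leftarrow a\to b\to b'$, and $B$ is $a\to a'\to b\to b'$. The complex $M$ combines them, with a 2-cell filling the triangle on $a,a',b$.

The source of $\beta_a$ is a whiskering of $a_0$, and its target is a whiskering of $\tilde a$. So, taking the cells $a$ in order of dimension, we can build $M$ by expansions of dimension greater than $k$ in two ways:

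- from $FB$, by attaching the pairs $(a_0,\beta_a)$;
- from $K$, by attaching the pairs $(\tilde a,\beta_a)$.

The first description, Lemma 1(b) and the induction hypothesis show that $M$ is $N$-connected. The second and Lemma 5(a) show that $K$ is a retract of $M$. This proves Step 1.

By Lemma 4, $Q=P^{k,N}$ is now a functor to ∞-groupoids, and $p_0,p_1$ are morphisms.

**Step 2: elementary expansions of dimension $k$.**

Let $X$ be an $N$-connected complex, and let $i\colon X\to Y=X[y,e]$ be an elementary expansion of dimension $k$, with $e\colon z\to y$. Let $r\colon Y\to X$ be the retraction with $ry=z$ and $re=1_z$. We construct a morphism
$$H\colon Y\to QY\qquad\text{with}\qquad p_0H=ir,\quad p_1H=\mathrm{id}.$$

First define a morphism $X\to QX$ with both ends the identity, one generator at a time. The boundary and the ends of the image of a generator are prescribed. A filler is needed only for generators of dimension between $k$ and $N$, and it exists because $X$ is $N$-connected. Composing with $Qi$ defines $H$ on $X$.

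Let $\omega\colon z\to z$ be the filler of $Hz$. Let $Hy$ be the $k$-cell with ends $z,y$ and filler $e*_k\omega$. It is parallel to $Hz$. Let $He\colon Hz\to Hy$ have ends $1_z$ and $e$. If $k<N$ it needs a filler, which by (2) must have the form
$$(e*_k\omega)*_k1_z\to e*_k\omega .$$
This exists, since $v*_k1_{sv}\simeq v$ for the generator $v$ of $FD_{k+1}$. So $H$ is defined. The two equations hold on generators, and hence everywhere.

Now let $a,b$ be parallel cells of $Y$ of dimension at most $N$. Then $Ha,Hb$ are parallel cells of $P^kY$. Choose $c\colon ra\to rb$ in $X$. By Corollary 3, $ic$ lifts along $p_0$ to a cell $Ha\to Hb$ of $P^kY$. Its $p_1$-end is a cell $a\to b$. Thus $Y$ is $N$-connected.

**Step 3: arbitrary expansions of dimension $k$.**

By Lemma 5(b), such an expansion is a retract of the result of two elementary expansions, of dimensions $k$ and $k+1$. Step 2 applies to the first, and the induction hypothesis applies to the second. ∎

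**Proof of Theorem B.** The complex $\mathrm{Cyl}\,A$ is obtained from $FA$ by the expansions $(a_1,\alpha_a)$. By Lemma 1(b) and Proposition 6, it is $N$-connected for every $N$. Apply Lemma 4 with $k=0$ and $N=\infty$. ∎

**Remark.** Theorem B goes well beyond Lanari's theorem. By Corollary 3, both $p_i$ are trivial fibrations. The map $(p_0,p_1)$ is also a fibration: given $S,x,y$, Lemma 2 solves
$$\alpha_T*_{n-1}L'x\simeq R'y*_{n-1}\alpha_S$$
for $\alpha_T$. Hence $\mathbb PX\to X\times X$ has the properties required in Lanari's criterion [L2, Theorem 3.1] for the canonical semi-model structure. Henry [H] reduced the homotopy hypothesis to the existence of that structure.
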